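\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\gen}[1]{\left\langle#1\right\rangle}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The generating and rank graphs of finite groups are expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two elements of a finite group are adjacent in the rank graph if they lie in a common generating set of minimal cardinality. For a $2$-generated group this is the generating graph. We prove that, once isolated vertices are discarded, these graphs have a uniform spectral gap: there is an absolute constant $\lambda<1$ such that, for every non-cyclic finite group, all the non-trivial eigenvalues of the natural random walk lie in $[-\lambda,\lambda]$. More generally, in a uniformly random generating tuple of any finite group, the correlation between the first entry and the remaining ones is at most $\lambda$.
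\end{abstract}

\maketitle

\section{Introduction}

Finite simple groups have many generating pairs, and these are evenly distributed. Guralnick and Kantor \cite{GK} showed that every non-trivial element belongs to one. Burness, Guralnick and Harper \cite{spread} showed that any two non-trivial elements have a common partner, in every finite group whose proper quotients are cyclic. In an arbitrary $2$-generated finite group the picture is very different: the proportion of generating pairs can be arbitrarily small, and most elements may have no partner at all. One would like to know how much of the even distribution survives.

The question is usually phrased in terms of a graph. Let $G$ be a non-cyclic finite group and let $d(G)$ be its minimal number of generators. Join two elements when some generating set of cardinality $d(G)$ contains both, and delete the isolated vertices. The result is the \emph{rank graph} $\Delta(G)$ of Lucchini and Nemmi \cite{LN}. For $d(G)=2$ it is the \emph{generating graph}, and the basic problem has been the following.

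\begin{con}\label{conj}
If $d(G)=2$, then $\Delta(G)$ is connected.
\end{con}

Crestani and Lucchini proved this for soluble groups \cite{CL3} and for direct powers of simple groups \cite{CL2}, and \cite{spread} covers the groups with cyclic proper quotients. Lucchini and Nemmi \cite{LN} proved it for all but finitely many almost simple groups. They also showed that $\Delta(G)$ is connected whenever $d(G)\geq3$.

Connectivity leaves room for bottlenecks, which might become narrower with each new chief factor. We show that there are none. Consider the walk on $\Delta(G)$ which, from a vertex $x$, chooses uniformly a generating set of cardinality $d(G)$ containing $x$, and moves to a random other member of it. For $d(G)=2$ this is the simple random walk on the generating graph.

\begin{thm}\label{main}
There is an absolute constant $\lambda<1$ such that, for every non-cyclic finite group $G$, the random walk on $\Delta(G)$ has $1$ as a simple eigenvalue and all its other eigenvalues in $[-\lambda,\lambda]$.
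\end{thm}

This is a special case of a statement about tuples of any length.

\begin{thm}\label{corr}
There is an absolute constant $\lambda<1$ with the following property. Let $G$ be a finite group, let $d\geq\max\{2,d(G)\}$ and let $(g_1,\dots,g_d)$ be a uniformly random generating $d$-tuple of $G$. Then, for all real functions $\varphi=\varphi(g_1)$ and $\psi=\psi(g_2,\dots,g_d)$,
$$|\cov(\varphi,\psi)|\leq\lambda\sqrt{\var\varphi\,\var\psi}.$$
\end{thm}

For a set $A$ of vertices, let $\vol A$ be the sum of their degrees.

\begin{cor}\label{cut}
Let $d(G)=2$ and let $V=A\cup B$ be a partition of the vertices of $\Delta(G)$. At least $(1-\lambda)\vol A\,\vol B/\vol V$ edges join $A$ to $B$. Consequently any two vertices $x,y$ are joined by at least $\frac{1-\lambda}2\min\{\deg x,\deg y\}$ edge-disjoint paths, and Conjecture \ref{conj} holds.
\end{cor}

The proof has three parts. A lemma of Gasch\"utz shows that the spectral gap can be estimated one normal subgroup at a time, with no accumulation of losses. Abelian normal subgroups are then handled directly. For a non-abelian crown, a wreath product acts transitively on the relevant tuples, and we prove that it is a product of boundedly many stabilisers.

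Several ideas are borrowed. The reduction to crowns, the wreath product and the use of Theorem \ref{known}(3) come from \cite{LN}, which builds on \cite{CL2}. The edge count in Proposition \ref{linked} refines one in \cite{LN}. Deducing a spectral gap from bounded generation is the method of Shalom \cite{Sh} and Kassabov \cite{Ka}, and the three-round routing in Proposition \ref{large} is modelled on the classical one for switching networks.

We use the classification of the finite simple groups, and we do not obtain an explicit value of $\lambda$. One input, Theorem \ref{known}(6), comes from the preprint \cite{bgh}, on which \cite{LN} also relies. It is needed only for finitely many almost simple groups.

Section \ref{sec:mono} treats monolithic groups, Section \ref{sec:crown} treats crown-based powers, and the theorems are proved in Section \ref{sec:exp}.

\section{The generating graph of monolithic groups}\label{sec:mono}

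We begin with the counting form of Gasch\"utz's lemma \cite{Ga}.

\begin{lemma}\label{gas}
Let $U$ be a normal subgroup and $Y$ a subset of a finite group $G$, and suppose that $\gen{Y,g_1,\dots,g_r}U=G$. The number of $(u_1,\dots,u_r)\in U^r$ with $\gen{Y,g_1u_1,\dots,g_ru_r}=G$ does not depend on $g_1,\dots,g_r$.
\end{lemma}

\begin{proof}
By M\"obius inversion it equals $\sum\mu(H,G)|H\cap U|^r$, where $H$ runs over the subgroups containing $Y$ with $HU=G$.
\end{proof}

In this section and the next, $L$ is a finite group with a unique minimal normal subgroup $N=S_1\times\dots\times S_m\cong S^m$, where $S$ is a non-abelian simple group. Let $X$ be the group of automorphisms of $L$ acting trivially on $L/N$, so that $N\leq X\leq\aut N$. Since $X/N$ centralises a subgroup of $\out S\wr\sym(m)$ which is transitive on the $m$ factors, we have $|X:N|\leq m|\out S|$. Fix $d\geq d(L)$ and $a_1,\dots,a_d$ with $L=\gen{a_1,\dots,a_d}N$, and put
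$$E=\{(g_1,\dots,g_d)\in a_1N\times\dots\times a_dN\mid \gen{g_1,\dots,g_d}=L\}.$$
The group $X$ acts freely on $E$. We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item $|E|\geq\frac{53}{90}|N|^d$ \cite{dl}, and $|E|/|N|^d\to1$ as $|N|\to\infty$, uniformly in $d$ \cite{lumo}.
\item If $d\geq3$, then every element of $a_1N$ is the first entry of at least $\frac{53}{90}|N|^{d-1}$ members of $E$ \cite[Lemmas 14 and 16]{LN}.
\item If $a\in L$ and $\gamma\in X$, then some element of $aN$ commutes with some element of $\gamma N$ \cite{cln}.
\item If every proper quotient of a finite group $H$ is cyclic and $z_1,z_2\in H\setminus\{1\}$, then $\gen{z_1,y}=\gen{z_2,y}=H$ for some $y\in H$ \cite{spread}.
\item If $S$ is a large enough group of Lie type, $x,b\in\aut S$ and $x\neq1$, then the proportion of $y\in bS$ with $\gen{x,y}\geq S$ is at least a positive absolute constant \cite{fgg}.
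\item If $x,b\in\aut S$ and $x\neq 1$, then $\gen{x,y}\geq S$ for some $y\in bS$ \cite{bgh}.
\end{enumerate}
\end{thm}

Part (6) follows from (4) and Lemma \ref{gas} when $\gen{S,x,b}/S$ is cyclic, and from (5) for all but finitely many of the other groups. We also need two numerical facts. The order formulae give $|\out S|\leq\log_2|S|$ and $|\out S|\leq|S|/30$. The class number of an almost simple group $A$ satisfies $k(A)\leq|A|^{0.41}$ \cite{FG}.

A \emph{coordinate} is one of the following functions of a $d$-tuple. For $d\geq3$ the coordinates are $g_1$, $(g_2,\dots,g_d)$ and $g_1g_2$. For $d=2$ they are the primitive words in $g_1,g_2$, that is, the members of bases of the free group. If $w$ is a coordinate, a \emph{$w$-line} is a non-empty fibre of $w$ on $E$. The group $X$ permutes the $w$-lines. We say that $E$ is \emph{linked} if any two of its points can be joined by a sequence of intersecting lines.

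A \emph{frame} $(u,v)$ is a basis of the free group if $d=2$, and is the pair $(g_1,(g_2,\dots,g_d))$ if $d\geq3$. It identifies $a_1N\times\dots\times a_dN$ with a product $I\times J$, where $I$ is a coset of $N$ and $|J|=|N|^{d-1}$. The \emph{density} of a $u$-line or of a $v$-line is its cardinality divided by $|J|$ or by $|I|$, respectively.

Our first aim is to find lines of large density.

\begin{lemma}\label{roots}
Let $\rho(S)|S|$ be the largest number of square roots of an element of $\aut S$. Then $\rho(A_5)=13/30$, and $\rho(S)\leq0.42$ in all other cases.
\end{lemma}

\begin{proof}
Put $A=\aut S$. By the Frobenius--Schur formula,
$$\rho(S)|S|\leq\sum_{\chi\in\mathrm{Irr}(A)}\chi(1)\leq\sqrt{k(A)|A|},$$
so $\rho(S)\leq|\out S|^{0.705}|S|^{-0.295}$. This suffices for $|S|>9500$, as $|\out S|\leq\log_2|S|$. It suffices for $660\leq|S|\leq9500$, where $|\out S|\leq4$, and for $\mathrm{PSL}_2(7)$ and $\mathrm{PSL}_2(8)$. For $A_6$ use $k(A)=13$. For $A_5$ the sum of the degrees is $26$, which is the number of square roots of $1$.
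\end{proof}

\begin{lemma}\label{degree}
Let $m\geq2$ and $L=\gen{x,b}N$, and suppose that $x$ moves at least half of the factors $S_i$. Then $\gen{x,y}=L$ for at least one sixth of the elements $y\in bN$.
\end{lemma}

\begin{proof}
Let $\sigma\in\sym(m)$ be induced by $x$. Let $s\geq\max\{2,m/2\}$ be the number of points it moves, and $c$ its number of cycles, fixed points included. Choose $y\in bN$ at random, so that its $m$ components are independent and uniform in cosets of $S$. Put $H=\gen{x,y}$, and let $Y\leq\aut S$ be the group induced by $N_H(S_1)$ on $S_1$.

In the Schreier graph of $x,y$ on $\{1,\dots,m\}$, fix a spanning tree with $m-c$ edges labelled $x$. There are $t=m-c+1\geq 1+s/2$ edges labelled $y$ outside the tree, and they give $t$ Schreier generators of $N_H(S_1)$. Given the components of $y$ along the tree, these generators induce independent uniform elements of cosets of $S$. Hence $Y\geq S$ with probability at least $53/90$, by Theorem \ref{known}(1) for almost simple groups. For $S=A_5$ the bound is $19/30$, the well-known value for both $A_5$ and $\sym(5)$.

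If $Y\geq S$ and $H\neq L$, then $H\cap N$ is either trivial or a proper subdirect subgroup of $N$. We bound the probabilities of these two events.

If $H\cap N=1$, the action on $S_1$ gives an epimorphism from $N_L(S_1)/N$ onto the almost simple group $N_L(S_1)/C_L(S_1)$. It determines the automorphisms induced by the $t$ Schreier generators. Its kernel is the centraliser of a non-abelian chief factor. The non-abelian composition factors of $N_L(S_1)/N$ are those of a subgroup of $\sym(m-1)$, and have order divisible by $4$. So there are none if $m\leq5$, and at most $m/2\leq s$ in general. There are therefore at most $s|\aut S|$ epimorphisms. The first event is impossible for $s=2$, and otherwise has probability at most $s|\out S||S|^{1-t}<0.003$.

In the second event $H\cap N$ is a product of full diagonal subgroups. Thus $H$ normalises a product $D$ of full diagonal subgroups, one for each block of some system of minimal blocks for $L$ on $\{1,\dots,m\}$. Here the blocks have size $r\geq2$, and $r=m$ is allowed. Distinct minimal blocks share at most one point, so there are at most $m-1\leq2s-1$ such systems.

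Fix one of them, and consider the subgroups $D$ with $N_L(D)N=L$. By minimality of the blocks, the $N$-orbit of $D$ is determined by the isomorphism which $D$ defines between two given factors in one block, taken modulo inner automorphisms. So there are at most $|\out S|$ orbits. The probability that $y$ normalises $D$ is the reciprocal of the length of its orbit. The system therefore contributes at most the sum, over the orbits, of the proportion of members normalised by $x$. Each proportion is a product over the cycles of $\sigma$ on the blocks, whose factors are bounded as follows.
\begin{itemize}
\item A cycle of $l\geq2$ blocks gives at most $|S|^{-(r-1)(l-1)}\leq|S|^{-rl/4}$.
\item Suppose that $r\geq3$, and that $\sigma$ fixes a block, has $c'$ cycles on it and moves $s'$ of its points. There are $|S|^{r-1}$ diagonals on this block in the given orbit. An invariant one is determined by the automorphism which $x$ induces on it, and by one isomorphism for each cycle other than the first. So there are at most $|S|^{c'}$ invariant ones, and at most $|S|^{c'-1}$ if $\sigma$ fixes a point of the block. The factor is at most $|S|^{-s'/4}$.
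\item Suppose that $r=2$ and that $\sigma$ swaps the two points of a block, with $x$ acting as $(z,z')\mapsto(z'^\beta,z^\alpha)$. The diagonal $\{(z,z^\phi)\}$ is invariant exactly when $(\phi\beta)^2=\alpha\beta$. The factor is at most $\rho(S)$, even after summing over all the orbits.
\end{itemize}
Hence a system with $j\geq1$ swapped blocks contributes at most $\rho(S)^j|S|^{-(s-2j)/4}$, where $s-2j$ is $0$ or at least $4$. Any other system contributes at most $|\out S||S|^{-\lceil s/4\rceil}$. At most one system has $2j=s$.

Put $\rho=13/30$, and note that $|S|^{-1/2}\leq\rho$. For $s\geq4$ the total is at most
$$\rho^{(s-4)/2}\Big(\rho^2+\frac{2s-2}{30}\Big)<0.39.$$
For $s=3$ it is at most $5/30$. For $s=2$ the two moved points lie in a common block of every system, so there is only one system and the total is at most $\max\{\rho(S),1/30\}$. The result follows, since $\frac{53}{90}-0.42>\frac16$ and $\frac{19}{30}-\frac{13}{30}>\frac16$.
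\end{proof}

If $d=2$ and $m\geq2$, the sets of factors fixed by $a_1$, $a_2$ and $a_1a_2$ are pairwise disjoint, so two of them have size at most $m/2$. The corresponding two words among $g_1,g_2,g_1g_2$ form a frame, which we call \emph{good}. By Lemma \ref{degree}, in a good frame every element of $I$ or $J$ defines a line of density at least $1/6$.

\begin{prop}\label{dense}
There is an absolute constant $0<\eta\leq1/6$ such that, for all but finitely many $L$ and all $d,a_1,\dots,a_d$, there is a frame $(u,v)$ in which every point of $E$ lies on a $u$-line or a $v$-line of density at least $\eta$. If $d=2$, the words $u,v$ have length at most $2$.
\end{prop}

\begin{proof}
For $d\geq3$ use Theorem \ref{known}(2), and for $d=2$ and $m\geq2$ take a good frame. If $d=2$ and $m=1$, take $(g_1,g_2)$. By Theorem \ref{known}(5) we may assume that $S=A_n$ with $n$ large. One member $x$ of any generating pair fixes at most $n/2$ points. It suffices to show that $\gen{x,y}\geq A_n$ with probability bounded away from $0$, when $y$ is uniform in a coset of $A_n$.

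There are at least $n/6$ disjoint pairs $\{i,i^x\}$ with $i\neq i^x$. Let $k\leq n/2$, and form a set by choosing each point independently with probability $k/n$. This set is $x$-invariant with probability at most $e^{-k/6}$, and has size $k$ with probability at least a constant times $k^{-1/2}$. So the proportion of $k$-sets which are $x$-invariant is $O(\sqrt k\,e^{-k/6})$. The element $y$ fixes a given $k$-set with probability at most $2/\binom nk$. Hence the probability that $\gen{x,y}$ has an orbit of size in $(k_0,n/2]$ is exponentially small in $k_0$.

On the other hand, the probability that $y$ has no cycle of length at most $k_0$ tends to $\exp(-\sum_{k\leq k_0}1/k)\geq1/(ek_0)$. Fixing $k_0$ large, we find that $\gen{x,y}$ is transitive with probability bounded away from $0$. Finally, the probability that $y$ lies in a transitive subgroup not containing $A_n$ tends to $0$ by \cite{LP}.
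\end{proof}

For the finitely many groups left out we need only qualitative information. Since we do not know which groups they are, we obtain it for every $L$.

Let $S$ be of Lie type in characteristic $p$, and write $S=O^{p'}(\mathbf G^F)$ with $\mathbf G$ simple of adjoint type. Let $A_0\leq\aut S$ be generated by the inner-diagonal automorphisms together with, when $S$ is untwisted of type $A$, $D$ or $E_6$, the graph automorphisms. Then $\aut S/A_0$ is cyclic \cite[Theorem 2.5.12]{GLS}.

\begin{lemma}\label{split}
If $x\in A_0\setminus S$ and $\gen x\cap S=1$, then $C_S(x)$ contains a non-trivial element of order coprime to $|x|$.
\end{lemma}

\begin{proof}
Put $k=|x|$, which is also the order of $xS$. If $p\nmid k$ and $C_{\mathbf G}(x)^\circ$ is not a torus, then $C_S(x)$ has an element of order $p$, and we are done.

Suppose that $x$ is inner-diagonal. Then $p\nmid k$, so we may assume that $x$ is regular. Its order is then at least the Coxeter number, as one sees from its Kac coordinates. Comparison with the exponent of the group of outer diagonal automorphisms leaves only $S=\mathrm{PSL}^\epsilon_n(q)$ with $k=n$ dividing $q-\epsilon$. If $n=2$, the cyclic maximal torus containing $x$ meets $S$ in a non-trivial group of odd order.

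Let $n\geq3$, and let $Z$ be the centre of $\mathrm{GL}_n^\epsilon(q)$. A preimage of $x$ has characteristic polynomial $T^n-\zeta$, where $(-1)^{n-1}\zeta$ generates $Z/Z^n$. The order $e$ of $\zeta$ in $Z/Z^n$ is $n$, or possibly $n/2$ when $n\equiv2\pmod4$. In particular $e\geq3$. The preimage is centralised by a cyclic group of order $q^e-\epsilon^e$. By Zsigmondy's theorem this order has a prime divisor not dividing $q-\epsilon$; the exceptions to that theorem are excluded because $n\mid q-\epsilon$ and $S$ is simple. An element of this prime order is as required.

Suppose now that $x$ is not inner-diagonal. Then $k\in\{2,3,4\}$. If $k$ is prime, the lists in \cite[Tables 4.5.1 and 4.7.3A, Proposition 4.9.2]{GLS} show that $C_S(x)$ has a section $\mathrm{PSL}_2(q)$, so its order is divisible by $6$. If $k=4$, then $\mathbf G$ has type $D_n$ with $n\geq4$, and $p$ is odd. Up to triality, $x$ lifts to an element of $\mathrm O_{2n}(\overline{\mathbb F}_p)$ of determinant $-1$. This element has the eigenvalue $1$, so its fourth power is $1$. Its connected centraliser is $\mathrm{SO}_a\times\mathrm{SO}_b\times\mathrm{GL}_c$ with $a,b$ odd and $a+b+2c\geq8$, which is not a torus.
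\end{proof}

\begin{prop}\label{linked}
The set $E$ is linked.
\end{prop}

\begin{proof}
If $d\geq3$, any two $g_1$-lines meet a common $(g_2,\dots,g_d)$-line, since $53/90>1/2$.

Let $d=2$ and $m\geq2$, and take a good frame $(u,v)$. Suppose that $E$ is not linked, and choose one of its components. In the three cosets in which $u$, $v$ and $uv$ take their values, regarded as disjoint sets, colour red the values taken on this component and colour blue everything else. Every component accounts for at least $1/6$ of the values of $u$ and of $v$. Fixing $u$ and varying $v$ shows that the same is true of $uv$. So the red density in each coset lies in $[1/6,5/6]$.

For a random point of $I\times J$, the values of $u,v,uv$ are pairwise independent. Any two of them therefore have different colours with probability at least $5/18$. A triple which is not monochromatic contains exactly two such pairs, so the triple is not monochromatic with probability at least $5/12$. But the triple is monochromatic at every point of $E$, and $5/12>37/90$. This contradicts Theorem \ref{known}(1).

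Let $d=2$ and $m=1$. If $L/S$ is not cyclic, then $S$ is of Lie type, where we count $A_6$ as $\mathrm{PSL}_2(9)$. By the Euclidean algorithm there is a frame $(u,v)$ with cosets $I=aS$ and $J=bS$ such that $a\in S$ if $L/S$ is cyclic, and $a\in A_0\setminus S$ otherwise.

Let $x_1,x_2\in aS$ have non-trivial powers $z_1,z_2\in S$. By Theorem \ref{known}(4) there is $y$ with $\gen{z_1,y}=\gen{z_2,y}=\gen{S,b}$. Replacing $y$ by another generator of $\gen y$, we may assume that $y\in bS$. Then $\gen{x_1,y}=\gen{x_2,y}=L$, so the $u$-lines of $x_1$ and $x_2$ lie in the same component. If $x$ is any other value of $u$ on $E$, then $x\notin S$ and $\gen x\cap S=1$. Let $z$ be given by Lemma \ref{split}. The group $\gen{xz}$ contains $x$ and $z$. So $xz$ has a non-trivial power in $S$, and every partner of $x$ is a partner of $xz$. Thus all $u$-lines lie in one component.
\end{proof}

\begin{lemma}\label{fixline}
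Every coset of $N$ in $X$ contains an element stabilising a line. If $d=2$, this can be taken to be a $g_1$-line, a $g_2$-line or a $g_1g_2$-line.
\end{lemma}

\begin{proof}
Let $\gamma\in X$. By Theorem \ref{known}(3), it is enough to find a coordinate which takes, on $E$, every value in its coset of $N$. For $d\geq3$ take $g_1$. For $d=2$ and $m\geq2$ take a member of a good frame. For $d=2$, $m=1$ and $L\neq S$, choose $i$ with $a_i\notin S$ and apply Theorem \ref{known}(6) to $g_i$. Finally, if $d=2$ and $L=S$, then $\gamma$ fixes a non-trivial element of $S$ by \cite{Ro}, and this element is a value of $g_1$ by \cite{GK}.
\end{proof}

\section{Crown-based powers}\label{sec:crown}

The crown-based power $L_\delta$ consists of the elements of $L^\delta$ whose entries are congruent modulo $N$. A $d$-tuple of elements of $L_\delta$ lying over $(a_1N,\dots,a_dN)$ may be read as a $\delta$-tuple of points of $a_1N\times\dots\times a_dN$. It generates $L_\delta$ if and only if these points belong to $E$ and lie in distinct $X$-orbits; see \cite[Section 2]{dv} and \cite[Lemma 11]{LN}.

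Let $K$ be the group of permutations of $E$ commuting with $X$, written on the left. It is isomorphic to $X\wr\sym(|E|/|X|)$, and it is transitive on the $\delta$-tuples just described. Note that $|E|/|X|\geq3$, by Theorem \ref{known}(1) and our bound on $|X:N|$. From now on \emph{orbit} means $X$-orbit on $E$. For a union $A$ of orbits, let $K(A)\leq K$ consist of the elements supported on $A$.

For a coordinate $w$, let $K_w\leq K$ be the subgroup stabilising every $w$-line. Fix an integer $\ell\geq2$. Let $\cW$ be the set of all three coordinates if $d\geq3$, and of all coordinates of length at most $\ell$ if $d=2$. Put $\cK=\bigcup_{w\in\cW}K_w$, and let $\cK^b$ be the set of products of $b$ elements of $\cK$. The goal of this section is the following.

\begin{thm}\label{bounded}
There are absolute constants $\ell$ and $b$ such that $K=\cK^b$ for all $L$, $d$ and $a_1,\dots,a_d$.
\end{thm}

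If $e,f\in E$ lie in distinct orbits, the \emph{transposition} $\tau(e,f)\in K$ exchanges $e^\beta$ and $f^\beta$ for all $\beta\in X$, and fixes the other points. A \emph{matching} is a product, possibly empty, of transpositions with disjoint supports. For $\gamma\in X$, the \emph{twist} $t(e,\gamma)$ sends $e^\beta$ to $e^{\gamma\beta}$ and fixes the other orbits pointwise. If $e,f$ lie on one $w$-line, then $\tau(e,f)\in K_w$. If $e,e^\gamma$ lie on one $w$-line, then $t(e,\gamma)\in K_w$.

The orbits meeting a given $w$-line form a \emph{$w$-class}. The $w$-classes partition the set of orbits, and all the orbits in a class meet a line of that class in the same number of points. We shall use the following observation.

\smallskip
\noindent$(*)$ \emph{Let $e_1,\dots,e_r$ lie in distinct orbits, and likewise $f_1,\dots,f_r$. If $e_i$ and $f_i$ lie on a common $w$-line for every $i$, then some element of $K_w$ maps each $e_i$ to $f_i$.}
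\smallskip

Indeed, one extends the given map on orbits to a permutation of each class, and matches each remaining orbit with its image along a line.

\begin{lemma}\label{wreath}
Let $A$ be a union of at least three orbits and let $e\in A$. Every element of $K(A)$ is a product of six matchings in $K(A)$ and a twist at $e$. For $n\in N$, the twist $t(e,n)$ is a product of six matchings in $K(A)$.
\end{lemma}

\begin{proof}
Identify $K(A)$ with $X\wr\sym(r)$, using orbit representatives of which $e$ is the last. Every permutation is a product of two elements of order at most $2$. Solving for one entry after another, we can write any element of $X^r$ as
$$(h_1,h_1^{-1},h_3,h_3^{-1},\dots)\,(1,h_2,h_2^{-1},\dots)\,(1,\dots,1,\gamma).$$
Since $\tau(f,f'^h)\tau(f,f')=t(f,h^{-1})t(f',h)$, each of the first two factors is a product of two matchings. Finally $n=[h,k]$ for some $h,k\in N$ by \cite{LOST}, and
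$$(h^{-1},h)(k^{-1},k)(hk,(hk)^{-1})=([h,k],1).\qedhere$$
\end{proof}

\begin{lemma}\label{grow}
Let $B\subseteq B'$ be unions of orbits with $|B'\setminus B|\leq|B|/2$. Suppose that $B'\setminus B$ is covered by $w$-lines having at least half of their points in $B$. Then some $k\in K_w$ maps $B'\setminus B$ into $B$ and satisfies
$$K(B')=K(B)\cdot kK(B)k^{-1}\cdot K(B).$$
\end{lemma}

\begin{proof}
In each $w$-class meeting $B'\setminus B$, at least half of the orbits lie in $B$. So there is a matching $k\in K_w$ pairing the orbits of $C=B'\setminus B$ with distinct orbits of $B$. We have $C\subseteq kB$ and $|B\cap kB|=|B|-|C|\geq|C|$. Given $h\in K(B')$, we can therefore choose $h_3\in K(B)$ with $h_3h^{-1}C\subseteq kB$. Next choose $h_2\in K(kB)=kK(B)k^{-1}$ agreeing with $hh_3^{-1}$ on $h_3h^{-1}C$. Then $hh_3^{-1}h_2^{-1}$ fixes $C$ pointwise, and so lies in $K(B)$.
\end{proof}

\begin{prop}\label{large}
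There is an absolute constant $b$ such that, for all but finitely many pairs $(L,d)$, we have $K=\cK^b$ with $\ell=2$, for all $a_1,\dots,a_d$.
\end{prop}

\begin{proof}
Below, $o(1)$ refers to the limit in which $(L,d)$ leaves every finite set. By Theorem \ref{known}(1), $|E|/|N|^d=1-o(1)$; for fixed $L$ and $d\to\infty$ this is clear. If $L$ is one of the exceptions to Proposition \ref{dense}, we may assume that $d\geq3$, and then the conclusion of that proposition holds by Theorem \ref{known}(2). So we have a frame $(u,v)$ as in Proposition \ref{dense}, and we regard $E$ as a subset of $I\times J$.

Let $V$ be the set of $x\in I$ such that the $u$-line of $x$ has density at least $0.9$ and $|C_X(x)|\leq|J|/100$. We have
$$\sum_{x\in I}|C_X(x)|\leq\sum_{\gamma\in X}|C_N(\gamma)|\leq|X|\,k(N)\leq|I|\,|N|^{0.41}\log_2|N|.$$
Hence $|V|=(1-o(1))|I|$. Similarly, all but $o(|J|)$ elements of $J$ define $v$-lines of density at least $\eta$. We may assume that both exceptional sets have density at most $\eta/2$. Let $A$ be the union of the $u$-lines of the elements of $V$. Then $|E\setminus A|\leq|A|/2$, and every $u$-class in $A$ contains at least $90$ orbits.

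\emph{Step 1: every matching in $K(A)$ lies in $\cK^{287}$.} Call a matching \emph{sparse} if it moves at most one tenth of the orbits of each $u$-class. Every matching in $K(A)$ is a product of $41$ sparse ones. To see this, distribute its transpositions one at a time among $41$ sets. A transposition involves at most two classes. A set with no room for two more orbits of a class already holds at least one twentieth of that class. So each class rules out at most $20$ sets.

Now let $\tau=\prod_i\tau(e_i,e_i')$ be sparse. Choose $e_i''$ on the $u$-line of $e_i$ so that all the points $e_i,e_i''$ lie in distinct orbits. We look for $k\in K_uK_vK_u$ which sends each $e_i$ to itself and each $e_i'$ to $e_i''$. The sources of this assignment occupy at most one tenth of each class, and the targets at most one fifth.

We treat the source--target pairs in turn. For a source $(x,y)$ with target $(x',y')$, choose $z\in J$ with the following properties:
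\begin{itemize}
\item $f=(x,z)$ and $f'=(x',z)$ belong to $E$;
\item $f$ is not in the orbit of an earlier $f$;
\item $f'$ is not in the orbit of an earlier $f'$.
\end{itemize}
At least $0.8|J|$ elements satisfy the first condition. The other two exclude at most $0.1|J|$ and $0.2|J|$ of them, so $z$ exists. By $(*)$, an element of $K_u$ sends every source to its $f$, an element of $K_v$ sends every $f$ to its $f'$, and an element of $K_u$ sends every $f'$ to its target. This gives $k$. Since $k\tau k^{-1}=\prod_i\tau(e_i,e_i'')\in K_u$, we have $\tau\in\cK^7$.

\emph{Step 2: passing from $A$ to $E$.} Let $A'$ be the union of $A$ and the $v$-lines of density at least $\eta$. By the bounds on the two exceptional sets, each of these $v$-lines has at least half of its points in $A$, and each $u$-line of density at least $\eta$ has at least half of its points in $A'$. Such $u$-lines cover $E\setminus A'$. So Lemma \ref{grow} applies to $A\subseteq A'$ and to $A'\subseteq E$. It shows that $K$ is a product of nine conjugates of $K(A)$ by elements of $\cK^2$, and that every point of $E$ is mapped into $A$ by an element of $\cK^2$.

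\emph{Step 3: twists.} Fix $e\in A$ and $\gamma\in X$. By Lemma \ref{fixline}, $t(f,\gamma')\in\cK$ for some $f\in E$ and $\gamma'\in\gamma N$. We can move $f$ to $e$ by an element of $\cK^2$ followed by at most two transpositions in $K(A)$. Conjugating, we see that $t(e,\gamma')$ is a product of boundedly many elements of $\cK$. By Step 1 and Lemma \ref{wreath}, the same holds for $t(e,\gamma)$, and then for every element of $K(A)$. Step 2 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Only finitely many choices of $L,d,a_1,\dots,a_d$ remain. By Proposition \ref{linked}, we may fix $\ell$ so that in each of them $E$ is linked using only coordinates from $\cW$. It then suffices to show that $H=\gen{\cK}$ equals $K$.

Choose orbit representatives $e_1,\dots,e_r$ such that each $e_j$ with $j>1$ shares a line with an earlier one. Then $H$ contains all the $\tau(e_i,e_j)$. Hence the set
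$$Y=\{\gamma\in X\mid\tau(e_i,e_j^\gamma)\in H\}$$
is the same for all $i\neq j$. Since $r\geq3$, we can conjugate $\tau(e_1,e_2^\gamma)$ by $\tau(e_2,e_3^\beta)$, obtaining $\tau(e_1,e_3^{\beta\gamma})$. So $Y$ is a subgroup.

If $e_i$ and $e_j^\gamma$ share a line, then $\gamma\in Y$. This is clear for $i\neq j$. For $i=j$, take $l\neq i$ and conjugate $\tau(e_l,e_i)$ by $t(e_i,\gamma)\in\cK$. It follows that $\{e_i^\gamma\mid 1\leq i\leq r,\ \gamma\in Y\}$ contains every line that it meets, whence $Y=X$. Thus $H$ contains all matchings. As in Step 3 above, Lemmas \ref{fixline} and \ref{wreath} now give $H=K$.
\end{proof}

\begin{rem}
For $L=S$ simple and $d=2$, Theorem \ref{bounded} bounds the diameter of $\Delta(S^\delta)$ by an absolute constant. This disagrees with the unboundedness statement of \cite[Theorem 5.4]{CL2}, which is recalled in \cite{LN} and which we do not use. For $S=\mathrm{SL}_2(2^p)$, few elements of $S$ are centralised by an outer automorphism. Nevertheless, the stabiliser of a vertex of $\Delta(S^\delta)$ can act by field automorphisms on a large proportion of the factors at once, provided that it also exchanges these factors in pairs. Step 1 above exploits such elements.
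\end{rem}

\section{Expansion of the rank graph}\label{sec:exp}

Fix $\ell$ and $b$ as in Theorem \ref{bounded}, and keep the notation $\cW$. For a finite group $G$ and $d\geq\max\{2,d(G)\}$, let $\Omega(G)$ be the set of generating $d$-tuples of $G$. We equip each non-empty subset $\Phi\subseteq\Omega(G)$ with the uniform probability and the associated $L^2$-norm. For $w\in\cW$, let $P_w$ be the orthogonal projection onto the functions on $\Phi$ which depend only on $w$. We write $P$ and $Q$ for the projections given by $g_1$ and by $(g_2,\dots,g_d)$, and put
$$\cE_\Phi(f)=\sum_{w\in\cW}\|f-P_wf\|^2.$$
We say that $\Phi$ has \emph{constant} $C$ if $\var f\leq C\,\cE_\Phi(f)$ for every real function $f$ on $\Phi$.

\begin{lemma}\label{quot}
Let $U$ be a normal subgroup of $G$. If $\Omega(G/U)$ and all the fibres of $\Omega(G)\to\Omega(G/U)$ have constant $C$, then so does $\Omega(G)$.
\end{lemma}

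\begin{proof}
By Lemma \ref{gas} the fibres have equal size, so we may regard $L^2(\Omega(G/U))$ as a subspace of $L^2(\Omega(G))$. Let $\Pi$ be the projection onto it.

The same lemma shows that, given $g_1$, the image of a random tuple is uniform among the members of $\Omega(G/U)$ with first entry $g_1U$. The analogous statement holds given $(g_2,\dots,g_d)$. It also holds for the other coordinates, since each of them is carried to $g_1$ by an automorphism of the free group. Therefore each $P_w$ preserves $L^2(\Omega(G/U))$, and acts there as the corresponding projection for $G/U$. Being self-adjoint, $P_w$ commutes with $\Pi$. Writing $f'=f-\Pi f$, we obtain
$$\var f=\var\Pi f+\|f'\|^2,\qquad\cE_{\Omega(G)}(f)=\cE_{\Omega(G/U)}(\Pi f)+\cE_{\Omega(G)}(f').$$
Now $f'$ has mean zero on every fibre $\Phi$, so $\|f'\|^2$ is at most $C$ times the average of the numbers $\cE_\Phi(f')$. This average is at most $\cE_{\Omega(G)}(f')$, because conditioning on the fibre as well as on $w$ can only improve the approximation to $f'$.
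\end{proof}

\begin{lemma}\label{abel}
If $U$ is an abelian minimal normal subgroup of $G$, then every fibre $\Phi$ of $\Omega(G)\to\Omega(G/U)$ has constant $60$.
\end{lemma}

\begin{proof}
Write the tuples lying over the given one as $(g_1u_1,\dots,g_du_d)$, and put $u'=(u_2,\dots,u_d)$. Such a tuple fails to generate $G$ exactly when it generates a complement of $U$. Complements, if they exist, are parametrised by derivations. So the set $Z=U^d\setminus\Phi$ is empty or is a coset of a subgroup $Z_0$ of $U^d$. Regard $\Phi$ as the edge set of a bipartite graph between the values of $u_1$ and those of $u'$. Let $f$ have mean zero, and note that
$$\|f-PQf\|\leq\|f-Pf\|+\|f-Qf\|.$$

Suppose first that, on one side of the graph, any two non-isolated vertices have at least one third of the non-isolated vertices of the other side as common neighbours. The corresponding transition probabilities then overlap in mass at least $1/3$. The two-step walk therefore has all its non-trivial eigenvalues at most $2/3$, and $\|PQf\|\leq\sqrt{2/3}\,\|f\|$. This gives $\|f\|^2\leq60\,\cE_\Phi(f)$.

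This supposition holds if $\Phi$ is a product set. Otherwise, let $W=\{u'\mid(1,u')\in Z_0\}$, a proper subgroup of $U^{d-1}$. The non-neighbours of any $u_1$ form a coset of $W$ or the empty set, so the supposition holds if $W$ has index at least $3$. It also holds if $Z$ does not project onto the first factor $U$, since then at least half of the $u_1$ are adjacent to everything.

In the remaining case $Z_0$ has index $2$, and
$$\Phi=\{(u_1,u')\mid\chi(u_1)\chi'(u')=\epsilon\}$$
for a sign $\epsilon$ and non-trivial characters $\chi,\chi'$ of order $2$. The graph is a disjoint union of two complete bipartite graphs of equal size, and $PQ$ is the projection onto the span of $1$ and $\chi(u_1)$. Let $R=P_{g_1g_2}$. The coordinate $g_1g_2$ amounts to $z=u_1^{g_2}u_2$, and on $U^d$ this is independent of $u_1$ and also independent of $u'$. Hence, for every function $h$,
$$\sum_\Phi\chi(u_1)h(z)=\frac12\sum_{U^d}\big(\chi(u_1)+\epsilon\chi'(u')\big)h(z)=0.$$
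Thus $R\chi=0$, and $|\langle f,\chi\rangle|\leq\|f-Rf\|$. Finally,
$$\|f\|^2=\langle f,\chi\rangle^2+\|f-PQf\|^2\leq2\,\cE_\Phi(f).\qedhere$$
\end{proof}

\begin{lemma}\label{nonab}
Suppose that $G\neq1$ has no abelian minimal normal subgroup. Then $G$ has a normal subgroup $U\neq1$ such that every fibre $\Phi$ of $\Omega(G)\to\Omega(G/U)$ has constant $4b^2$.
\end{lemma}

\begin{proof}
The Frattini subgroup of $G$ is trivial. By \cite[Lemma 1.3.6]{cl} and \cite[Proposition 11]{crowns}, there are normal subgroups $U\neq1$ and $M$ of $G$ with the following properties:
\begin{itemize}
\item $G/M$ is a crown-based power $L_\delta$;
\item $U$ maps isomorphically onto its socle $N^\delta$;
\item a subgroup $H$ with $HU=HM=G$ equals $G$.
\end{itemize}
Here $N$ is non-abelian by hypothesis. Reduction modulo $M$ therefore identifies $\Phi$ with the set of generating tuples of $L_\delta$ over some $(a_1N,\dots,a_dN)$. So the group $K$ of Section \ref{sec:crown} acts transitively on $\Phi$. Since $U\cap M=1$, the subgroup $K_w$ preserves the value of $w$ in $G$.

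For $k\in K_w$ we have $(P_wf)\circ k=P_wf$, and hence $\|f-f\circ k\|\leq2\|f-P_wf\|$. Theorem \ref{bounded} now gives $\|f-f\circ k\|\leq2b\,\cE_\Phi(f)^{1/2}$ for all $k\in K$. The average of $f\circ k$ over $K$ is the mean of $f$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
By induction on $|G|$ and Lemmas \ref{quot}, \ref{abel} and \ref{nonab}, the set $\Omega(G)$ has constant $\max\{60,4b^2\}$. It remains to eliminate the auxiliary coordinates. Put $D(f)=\|f-Pf\|+\|f-Qf\|$.

An elementary Nielsen move $\nu$ inverts one entry, or multiplies it by another entry or its inverse. It permutes $\Omega(G)$ and preserves either $g_1$ or $(g_2,\dots,g_d)$. So $\|f-f\circ\nu\|\leq2D(f)$. Every $w\in\cW$ other than $(g_2,\dots,g_d)$ is the first entry of a product $\alpha$ of at most $\ell'$ such moves, where $\ell'$ is an absolute constant. The function $(P(f\circ\alpha^{-1}))\circ\alpha$ depends only on $w$, so
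$$\|f-P_wf\|\leq\|(1-P)(f\circ\alpha^{-1})\|\leq\|f\circ\alpha^{-1}-f\|+\|f-Pf\|\leq(2\ell'+1)D(f).$$
As $|\cW|$ is bounded, there is an absolute constant $C>1$ with $\var f\leq C\,D(f)^2$ for all $f$.

Apply this to $f=\varphi(g_1)$, normalised to have mean zero. Then $Pf=f$, so $\|f\|^2\leq C(\|f\|^2-\|Qf\|^2)$. Thus $\|Qf\|\leq\lambda\|f\|$ with $\lambda=\sqrt{1-1/C}$. If $\psi(g_2,\dots,g_d)$ has mean zero, then
$$|\langle f,\psi\rangle|=|\langle Qf,\psi\rangle|\leq\lambda\|f\|\,\|\psi\|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cut}]
Let $d=d(G)$. The entries of a generating $d$-tuple are distinct, and $(g_1,g_2)$ is one step of the stationary random walk on $\Delta(G)$, which is reversible. If $\varphi$ is an eigenfunction of mean zero, its eigenvalue is the correlation of $\varphi(g_1)$ and $\varphi(g_2)$. So Theorem \ref{main} follows from Theorem \ref{corr}.

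For the corollary, let $\varphi$ be the indicator function of $A$ and put $p=\vol A/\vol V$. Then
$$\Pr(g_1\in A,\ g_2\in B)=p(1-p)-\cov(\varphi(g_1),\varphi(g_2))\geq(1-\lambda)p(1-p),$$
which is the first assertion. In particular, every cut separating $x$ from $y$ contains at least $\frac{1-\lambda}2\min\{\deg x,\deg y\}$ edges, and Menger's theorem applies.
\end{proof}

We close with two comments. First, Theorem \ref{corr} extends to any $d$-generated profinite group. By Lemma \ref{gas}, the uniform measures for its finite quotients are compatible, so they define a probability measure on its generating $d$-tuples. The inequality passes from locally constant functions to all $L^2$-functions by density.

Second, in Corollary \ref{cut} it is essential to measure sets by volume and not by cardinality. Let $G$ be the direct square of the dihedral group of order $2k$, with $k\geq3$ odd. The vertices of $\Delta(G)$ are the $k^2$ pairs of reflections, together with the $2k\phi(k)$ pairs consisting of a reflection and a rotation of order $k$, where $\phi$ is Euler's function. The pairs of reflections form an independent set. Since $\phi(k)/k$ can be arbitrarily small, a set containing about half of the vertices can have a negligible proportion of them as neighbours. For $k=105$ the graph already has no Hamiltonian cycle, in contrast with the case of nilpotent groups \cite{HL}.

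\end{document}
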